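\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\rea}{\mathbf{R}}
\newcommand{\com}{\mathbf{C}}
\newcommand{\rat}{\mathbf{Q}}
\newcommand{\ints}{\mathbf{Z}}
\newcommand{\fld}{\mathbf{F}}
\newcommand{\ring}{\mathcal{O}}
\newcommand{\pack}{\mathcal{A}}
\newcommand{\words}{\mathcal{U}}
\newcommand{\probs}{\mathcal{P}}
\newcommand{\intd}[1]{\,\mathrm{d}#1}
\newcommand{\dimh}{\dim_{\mathrm{H}}}
\newcommand{\dimf}{\dim_{\mathrm{F}}}
\newcommand{\dimfm}{\dim_{\mathrm{FM}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[The Fourier dimension of the Apollonian gasket]
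{On the Fourier dimension of the Apollonian gasket and of continued fraction sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every integral Apollonian gasket has Fourier dimension exactly $1$,
although its Hausdorff dimension is $1.3056\ldots$, and that the residual set of
every integral Apollonian sphere packing has Fourier dimension exactly $2$.
On the line, the set of numbers with only even partial quotients has Fourier
dimension at most $1/2$, and there are Cantor sets generated by finitely many
M\"obius maps that have Hausdorff dimension arbitrarily close to $1$ and modified
Fourier dimension at most $1/2$. Thus non-linear conformal fractals need not be
Salem sets. In each case the obstruction is a theta series that is positive, or
positive on average, above the set. Finally we show that the obstruction for these
large Cantor sets is removed by a typical M\"obius change of coordinates.
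\end{abstract}

\maketitle

\section{Introduction}
Write $e(t) = e^{2\pi i t}$, let
$\widehat\mu(\xi) = \int e(-\xi \cdot x) \intd{\mu}(x)$, and let $\probs(A)$ be the set
of Borel probability measures that are carried by a Borel set $A \subset \rea^d$.
The \emph{Fourier dimension} $\dimf \mu$ of a measure is the supremum of those
$s \in [0, d]$ for which $|\widehat\mu(\xi)| \lesssim |\xi|^{-s/2}$, where $\lesssim$
denotes inequality up to a constant factor. Following Ekstr\"om, Persson and
Schmeling \cite{EPS}, we consider the \emph{Fourier dimension} and the
\emph{modified Fourier dimension} of $A$,
	\begin{align*}
	\dimf A &= \sup \left\{ \dimf \mu; \, \mu \in \probs(A) \right\}, \\
	\dimfm A &= \sup \left\{ \dimf \mu; \, \mu \in \probs(\rea^d), \, \mu(A) > 0 \right\}.
	\end{align*}
They satisfy $\dimf A \leq \dimfm A \leq \dimh A$, and $A$ is called a \emph{Salem set}
if all three are equal.

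The usual reason for a set not to be Salem is some linear structure. The set may lie
in a hyperplane, or it may be defined by restrictions on digits, like the middle-third
Cantor set and the counterexamples to stability in \cite{EPS}. Sets generated by
non-linear conformal maps appear to have no such structure. Large classes of them are
known to have positive Fourier dimension, and it is natural to expect that they are
Salem sets. In this paper we show that this fails for some of the most classical
examples, and for the following ones we find the exact value of the Fourier dimension.
By a \emph{ball} we mean an open round ball, an open half-space or the exterior of a
sphere.

\begin{definition}
Let $d \in \{2, 3\}$. A \emph{Descartes configuration} consists of $d + 2$ disjoint
and pairwise tangent balls in $\rea^d \cup \{\infty\}$. Each of its members can be
exchanged for exactly one other ball so that the result is again a Descartes
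configuration. The balls obtained by repeated exchanges form an
\emph{Apollonian packing}, and the complement of their union in $\rea^d$ is its
\emph{residual set}. The packing is \emph{integral} if all its curvatures are integers.
\end{definition}

The balls of an Apollonian packing are disjoint, and any two Apollonian packings in
$\rea^d$ are M\"obius images of each other \cite{boyd1, GLMWY}. For $d = 2$ the residual
set is the \emph{Apollonian gasket}, which has Hausdorff dimension $1.3056\ldots$
\cite{boyd2, mcmullen}. For $d = 3$ the packing is also named after Soddy, and the
Hausdorff dimension is numerically $2.4739\ldots$ \cite{BPP}. Our main result, proved in
Section~\ref{secapollo}, is that the residual set $K$ of any integral Apollonian packing
satisfies
	$$
	\dimf K = d - 1.
	$$
More precisely, no $\mu \in \probs(K)$ has $\widehat\mu(\xi) = o(|\xi|^{-(d-1)/2})$.
Thus no measure on the gasket has faster Fourier decay than arc length on a single one
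of its circles. The equality $\dimf K = d - 1$ also holds for packings that are typical
in the sense of Baire category.

In Section~\ref{seccf} we turn to the line. If $W$ is a set of words of positive
integers, all of the same length, let $E(W)$ be the set of continued fractions
$[a_1, a_2, \ldots] \in (0, 1)$ whose sequence of partial quotients is a concatenation of
words from $W$. We show that
	$$
	\dimf E(\{2, 4, 6, \ldots\}) \leq \frac{1}{2},
	$$
so that for instance $E(\{2, 4, \ldots, 14\})$ is not a Salem set. We also construct
finite sets $W$ for which $\dimh E(W)$ is arbitrarily close to $1$ and
$\dimfm E(W) \leq 1/2$. Hence no general lower bound for the Fourier dimension of
non-linear Cantor sets in terms of their Hausdorff dimension can exceed $1/2$.

These upper bounds depend on the arithmetic position of the set. In
Section~\ref{secmobius} we show that if $W$ is finite and $\delta = \dimh E(W)$, then for
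almost every $\alpha \in [0, 1]$ the image of $E(W)$ under $x \mapsto x / (1 + \alpha x)$
has Fourier dimension at least $(4\delta - 2)/3$. This is greater than $1/2$ when
$\delta > 7/8$, so the Fourier dimension of such a Cantor set can change when the
generating maps are conjugated by a M\"obius transformation.

\subsection{Previous work}
Kaufman \cite{kaufman} proved that the badly approximable numbers have positive Fourier
dimension. His method was developed by Queff\'elec and Ramar\'e \cite{QR} and by Jordan
and Sahlsten \cite{JS}, and it gives positive Fourier dimension for continued fraction
sets with restricted partial quotients whenever the Hausdorff dimension is greater than
$1/2$. Bourgain and Dyatlov \cite{BDy} proved polynomial Fourier decay for
Patterson--Sullivan measures of convex cocompact Fuchsian groups, and Li, Naud and Pan
\cite{LNP} treated Kleinian Schottky groups. Algom, Rodriguez Hertz and Wang \cite{ARW}
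and Baker and Sahlsten \cite{BS} obtained polynomial decay for general non-linear
iterated function systems on the line. Explicit exponents have recently been given by
Banaji and Yu \cite{BY} and by Lequen and Sahlsten \cite{LS}.

All of these are lower bounds, and little is known about the true values. Ekstr\"om and
Schmeling \cite{ES} ask for the Fourier dimension of a quadratic image of the
middle-third Cantor set. Sahlsten's survey \cite{sahlsten} contains numerics by Wormell
suggesting that a certain non-linear self-conformal measure is close to being Salem, and
Lai \cite{lai} points out that the Fourier dimension of the Apollonian gasket is unknown.
There are specially constructed smooth systems whose stationary measures decay slowly or
not at all \cite{ABRS, BB}. We are not aware of an earlier example of a non-Salem
attractor of an analytic system on the line that is not conjugate to a linear one.

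The idea of using theta series was suggested by the \emph{reciprocity obstructions}
found by Haag, Kertzer, Rickards and Stange \cite{HKRS} for Apollonian packings and by
Rickards and Stange \cite{RS} for continued fractions. They show that certain quadratic
residue symbols are constant along the relevant orbits, and such symbols determine the
signs of theta series near rational points. Their results are not used in our proofs.
Theta series on hyperbolic three-space occur in the work of Kubota \cite{kubota}. The
renormalisation of theta sums by continued fractions goes back to Hardy and Littlewood
\cite{HL}; see \cite{cellarosi} for a version with even partial quotients.

\subsection{Some remarks}
As in \cite[Lemma~6]{EPS}, an upper bound for the Fourier dimension is obtained by
integrating a test function whose sign on the set is known. For the gasket, the test
function at scale $1/R$ is bounded below by a positive constant, and its frequencies are
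proportional to squares of Gaussian integers. Only about $R$ of these have size at most
$R$, and the coefficients have size $R^{-1/2}$. The Fourier transform of a measure on
the gasket must therefore have average size $\gtrsim R^{-1/2}$ at these frequencies.

We do not determine the Fourier dimension of every Apollonian gasket, and
Section~\ref{secmobius} suggests that it may depend on the packing. The test function
for the gasket is unbounded, and for this reason it gives no bound for the modified
Fourier dimension. On the line we do not know whether the value $1/2$ is attained, or
whether the set of all badly approximable numbers is Salem.

\section{Quadratic series}	\label{secquad}
All the test functions in this paper are of the following kind.

\begin{definition}
A \emph{quadratic series of rank $m$} is a function on $\rea^d \times (0, \infty)$ of
the form
	$$
	T(z, h) = h^{m/4} \sum_{v \in \Lambda} c_v \, e^{-h|v|^2} e(z \cdot Q(v)),
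	$$
where $\Lambda$ is a lattice in $\rea^m$, the numbers $c_v$ are bounded, and
$Q \colon \Lambda \to \rea^d$ is a map such that $|Q(v)|$ is a fixed positive multiple of
$|v|^2$.
\end{definition}

\begin{lemma}	\label{testlemma}
Let $T$ be a quadratic series of rank $m$ and let $\mu$ be a finite measure on $\rea^d$
such that $\widehat\mu(\xi) = o(|\xi|^{-m/4})$ as $|\xi| \to \infty$. Then
	$$
	\lim_{h \to 0} \int T(z, h) \intd{\mu}(z) = 0.
	$$
\end{lemma}

\begin{proof}
Termwise integration gives
	$$
	\left| \int T(z, h) \intd{\mu}(z) \right| \lesssim
	h^{m/4} \sum_{v \in \Lambda} e^{-h|v|^2} |\widehat\mu(-Q(v))|.
	$$
Given $\varepsilon > 0$, all but finitely many $v$ satisfy
$|\widehat\mu(-Q(v))| \leq \varepsilon |v|^{-m/2}$. The exceptional terms contribute
$O(h^{m/4})$, and the others contribute $\lesssim \varepsilon$ since
	$$
	\sum_{v \in \Lambda \setminus \{0\}} e^{-h|v|^2} |v|^{-m/2} \lesssim h^{-m/4}
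	$$
for $0 < h \leq 1$.
\end{proof}

\section{The Fourier dimension of Apollonian packings}	\label{secapollo}
In this section we construct a quadratic series of rank $2(d - 1)$ whose real part is
invariant under a group of symmetries of one particular packing. The invariance reduces
the proof of positivity to a region where the first few terms dominate. The result is
then transferred to other packings by Poisson summation.

The two dimensions are treated together, with the notation
	$$
	\begin{array}{lllll}
	d = 2: \quad & \fld = \rea, \quad & \ring = \ints, & \varpi = 2, & k = 4, \\
	d = 3: & \fld = \com, & \ring = \ints[e^{\pi i / 3}], \quad & \varpi = \sqrt{-3}, \quad & k = 3.
	\end{array}
	$$
In both cases $k = |\varpi|^2$ and $\overline\varpi = \pm\varpi$, the dual lattice of
$\ring$ with respect to the Euclidean inner product is $(2/\varpi)\ring$, and for
$a \in \ring$,
	\begin{equation}	\label{congeq}
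	2\re(\varpi a) \equiv 0 \pmod{k}, \qquad
	|a|^2 \equiv
	\begin{cases}
	0 \pmod{k} & \text{if } a \in \varpi\ring, \\
	1 \pmod{k} & \text{if } a \notin \varpi\ring.
	\end{cases}
	\end{equation}
Points of $\rea^d$ are written $z = (x, y)$ with $x \in \fld$ and $y \in \rea$. M\"obius
transformations of $\rea^d \cup \{\infty\}$ are extended in the usual way to hyperbolic
isometries of the upper half-space $\{ (z, h); \, h > 0 \}$. In particular, the inversion
in the unit sphere is
	$$
	\iota(z, h) = \frac{(z, h)}{|z|^2 + h^2}.
	$$

Let $\pack_0$ be the Apollonian packing generated by the half-spaces $\{y < 0\}$ and
$\{y > 1\}$ and the balls with radius $1/2$ and centres $(t, 1/2)$, where
$t \in \{0, 1\}$ if $d = 2$ and $t \in \{0, 1, e^{\pi i/3}\}$ if $d = 3$. Let $\Gamma$ be
the group generated by $\iota$, the reflection $y \mapsto 1 - y$ and the translations
$x \mapsto x + t$ with $t \in \ring$. The inversion and the reflection permute the balls
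of the initial configuration. Exchanges that keep the two half-spaces correspond to
reflecting the interval or triangle of centres in one of its faces, so they produce all
translates of the initial configuration by $\ring$. Hence $\Gamma$ permutes the balls of
$\pack_0$.

\subsection{An invariant theta series}
For $v = (a, b) \in \fld^2 = \rea^{2(d-1)}$ let
	$$
	H(v) = \left( 2a\overline b, \, |a|^2 - |b|^2 \right) \in \rea^d,
	\qquad
	g_{z, h}(v) = \exp\left( -\pi h |v|^2 + \pi i \, z \cdot H(v) \right),
	$$
and note that $|H(v)| = |v|^2$.

\begin{lemma}	\label{gausslemma}
If $(z', h') = \iota(z, h)$ then
	$$
	(h')^{(d-1)/2} \, \widehat g_{z', h'} = h^{(d-1)/2} g_{-z, h}.
	$$
\end{lemma}

\begin{proof}
One has $z \cdot H(v) = v \cdot S_z v$, where
$S_z(a, b) = (ya + xb, \, \overline x a - yb)$. As a real linear map, $S_z$ is symmetric,
has trace $0$ and satisfies $S_z^2 = |z|^2 I$. Its eigenvalues are therefore $\pm|z|$,
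each with multiplicity $d - 1$. For $\re c > 0$ the Fourier transform of
$e^{-\pi c t^2}$ is $c^{-1/2} e^{-\pi t^2 / c}$. Using this with $c = h \mp i|z|$ in an
orthonormal basis of eigenvectors gives
	$$
	\widehat g_{z, h} = D^{-(d-1)/2} g_{-z/D, \, h/D}, \qquad \text{where } D = |z|^2 + h^2.
	$$
The lemma is this identity at the point $(z', h')$.
\end{proof}

Let $\zeta = e^{\pi i / k}$ and $\Lambda = \sqrt{2/k} \, (\varpi\ring \times \ring)$, and
define
	$$
	\Theta(z, h) = h^{(d-1)/2} \sum_{v \in \Lambda} g_{z, h}(v),
	\qquad
	F = \re(\zeta\Theta).
	$$
The lattice $\Lambda$ has covolume $1$, and its dual is
	$$
	\Lambda^* = \sqrt{2/k} \, (\ring \times \varpi\ring) = J\Lambda,
	\qquad \text{where } J(a, b) = (-\overline b, \overline a).
	$$
The map $J$ is an isometry and $H(Jv) = -H(v)$, so that
	\begin{equation}	\label{Jeq}
	g_{z, h}(Jv) = g_{-z, h}(v) = \overline{g_{z, h}(v)}.
	\end{equation}

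\begin{lemma}	\label{invlemma}
The function $F$ is invariant under $\Gamma$.
\end{lemma}

\begin{proof}
By Poisson summation, Lemma~\ref{gausslemma} and \eqref{Jeq},
	$$
	\Theta(\iota(z, h)) = h^{(d-1)/2} \sum_{v \in \Lambda^*} g_{-z, h}(v) = \Theta(z, h).
	$$
For the other generators, write $g_{z,h}[a, b] = g_{z,h}\big(\sqrt{2/k}\,(a, b)\big)$.
A translation by $t \in \ring$ multiplies $g_{z,h}[a, b]$ by
$e\big(2\re(\overline t a \overline b) / k\big)$, which equals $1$ for
$(a, b) \in \varpi\ring \times \ring$ by \eqref{congeq}.

It remains to consider the reflection. By \eqref{Jeq},
	$$
	2F(z, h) = h^{(d-1)/2} \sum_{a, b \in \ring} c(a, b) \, g_{z, h}[a, b],
	\qquad
	c(a, b) = \zeta \mathbf{1}_{\varpi\ring}(a) + \zeta^{-1} \mathbf{1}_{\varpi\ring}(b).
	$$
Since
	$$
	g_{(x, 1 - y), h}[a, b] =
	\zeta^{2(|a|^2 - |b|^2)} g_{(x, y), h}[\overline b, \overline a],
	$$
it suffices to check that
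$\zeta^{2(|a|^2 - |b|^2)} c(a, b) = c(\overline b, \overline a)$. If both or neither of
$a$ and $b$ lie in $\varpi\ring$, this is clear from \eqref{congeq}. If only $a$ does,
the identity reads $\zeta^{-2}\zeta = \zeta^{-1}$, and if only $b$ does, it reads
$\zeta^2\zeta^{-1} = \zeta$.
\end{proof}

Each ball $B$ is the boundary at infinity of a hyperbolic half-space. Let $\tau_B(P)$ be
the hyperbolic sine of the distance from the point $P$ to the complement of that
half-space. This quantity is M\"obius invariant. If $B$ is a round ball or a half-space
then $\tau_B(z, h) = 0$ whenever $z \notin B$. For $B = \{ y < 0 \}$ and for
$B = \{ |z - z_0| > \rho \}$ one has, respectively,
	\begin{equation}	\label{deptheq}
	\tau_B(z, h) = \frac{\max(-y, 0)}{h}
	\quad \text{and} \quad
	\tau_B(z, h) = \frac{\max(|z - z_0|^2 + h^2 - \rho^2, \, 0)}{2\rho h}.
	\end{equation}

\begin{proposition}	\label{posprop}
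If $\tau_B(P) \leq 1/8$ for all $B \in \pack_0$, then $F(P) \geq 1/100$.
\end{proposition}

\begin{proof}
Both the assumption and the value of $F$ are unchanged if $P$ is replaced by another
point $(x, y, h)$ of its $\Gamma$-orbit. Let $q = e^{-2\pi h / k}$ and
	$$
	\vartheta(q) = \sum_{a \in \ring} q^{|a|^2} =
	\begin{cases}
	1 + 2q + 2q^4 + 2q^9 + \ldots & \text{if } d = 2, \\
	1 + 6q + 6q^3 + 6q^4 + 12q^7 + 6q^9 + \ldots & \text{if } d = 3.
	\end{cases}
	$$
In the series
	\begin{equation}	\label{serieseq}
	h^{-(d-1)/2} \zeta\Theta = \sum_{a \in \varpi\ring, \, b \in \ring} \zeta g_{z, h}[a, b],
	\end{equation}
the constant term has real part $\cos(\pi/k) \geq 1/2$, and the absolute values of all
the terms add up to $\vartheta(q)\vartheta(q^k)$. If the orbit contains a point with
$h \geq 2$, then $\vartheta(q)\vartheta(q^k) < 1.1$ at that point, and so $F(P) \geq 0.4$.

Otherwise, choose a point of the orbit whose height $h$ is at least $0.99$ times the
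supremum of the heights. After a translation, and a reflection if necessary, it may be
assumed that $|x|^2 \leq 1/k$ and $y \leq 1/2$, since the covering radius of $\ring$ is
$1/\sqrt{k}$. The assumption for $B = \{y < 0\}$ gives $y \geq -h/8 \geq -1/4$. The image
of the point under $\iota$ has height $h/(|z|^2 + h^2)$, so $|z|^2 + h^2 \geq 0.99$ and
	$$
	h^2 \geq 0.99 - \frac{1}{k} - \frac{1}{4}.
	$$
Thus $h \geq 0.7$ and $q \leq 1/3$ if $d = 2$, and $h \geq 0.63$ and $q \leq 0.27$ if
$d = 3$.

The terms of \eqref{serieseq} with $a = 0$ and $|b| = 1$ have real part
$q\cos(\pi(1 - 2y)/k)$, which is non-negative since $0 \leq 1 - 2y \leq 3/2$. The sum of
the absolute values of the remaining non-constant terms is increasing in $q$, and is
therefore at most
	\begin{align*}
	\vartheta(3^{-1})\vartheta(3^{-4}) - 1 - \tfrac{2}{3}
	&< 1.692 \cdot 1.025 - \tfrac{5}{3} < 0.07 && \text{if } d = 2, \\
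	\vartheta(0.27)\vartheta(0.27^3) - 1 - 6 \cdot 0.27
	&< 2.772 \cdot 1.1182 - 2.62 < 0.48 && \text{if } d = 3.
	\end{align*}
In both cases $F(P) \geq 0.63 \cdot (0.5 - 0.48) > 1/100$.
\end{proof}

\subsection{Integral packings}
For $p \in \rea^d$, let $\pack_p'$ be the image of $\pack_0$ under
$z \mapsto \iota(z - p)$ and let $K_p$ be its residual set. Every Apollonian packing is
similar either to $\pack_0$ or to some $\pack_p'$. Call $p = (x_0, y_0)$ \emph{rational}
if $x_0 \in \rat\ring$ and $y_0 \in \rat$.

\begin{lemma}	\label{ratlemma}
If $\pack_p'$ is similar to an integral packing, then $p$ is rational.
\end{lemma}

\begin{proof}
The map $z \mapsto \iota(z - p)$ sends a hyperplane at distance $\rho$ from $p$ to a
sphere with curvature $2\rho$, and it sends a sphere with centre $z_0$ and radius $\rho$
to a sphere with curvature $\pm(|p - z_0|^2 - \rho^2)/\rho$. Thus, up to sign, the
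numbers
	$$
	2y_0, \qquad 2(1 - y_0), \qquad
	2\left( |x_0 - t|^2 + y_0^2 - y_0 \right) \quad \text{for } t \in \ring
	$$
are curvatures in $\pack_p'$. They are integer multiples of a common number, which is
rational because the first two add up to $2$. Hence $y_0 \in \rat$. Comparing a general
$t$ with $t = 0$ shows that $\re(x_0 \overline t) \in \rat$ for all $t \in \ring$, which
means that $x_0 \in \rat\ring$.
\end{proof}

\begin{lemma}	\label{cusplemma}
If $p$ is rational, then $\Theta_p(z, h) = \Theta(\iota(z, h) + (p, 0))$ is a quadratic
series of rank $2(d - 1)$.
\end{lemma}

\begin{proof}
One has $g_{z + p, h}(v) = e^{\pi i p \cdot H(v)} g_{z, h}(v)$. The quadratic form
$p \cdot H(v)$ takes rational values on $\Lambda$, so there is an integer $N \geq 1$ such
that $e^{\pi i p \cdot H(v)}$ is constant on the cosets of $N\Lambda$ in $\Lambda$. Hence
	$$
	e^{\pi i p \cdot H(v)} = \sum_{u \in U} c_u \, e(u \cdot v)
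	\qquad \text{for } v \in \Lambda,
	$$
where $U$ is a finite subset of $N^{-1}\Lambda^*$. Poisson summation and
Lemma~\ref{gausslemma} give
	$$
	\Theta_p(z, h) = h^{(d-1)/2} \sum_{u \in U} c_u \sum_{v \in \Lambda^*} g_{-z, h}(v - u).
	$$
This is a sum over the lattice $N^{-1}\Lambda^*$ with bounded coefficients, and it takes
the required form when the lattice is dilated by $\sqrt\pi$.
\end{proof}

\begin{theorem}	\label{apollothm}
Let $d \in \{2, 3\}$ and let $K$ be the residual set of an integral Apollonian packing in
$\rea^d$, or let $K = K_p$ with $p$ rational. Then every $\mu \in \probs(K)$ satisfies
	\begin{equation}	\label{limsupeq}
	\limsup_{|\xi| \to \infty} |\widehat\mu(\xi)| |\xi|^{(d-1)/2} > 0,
	\end{equation}
and
	$$
	\dimf K = d - 1.
	$$
\end{theorem}

\begin{proof}
Both statements are invariant under similarities, so by Lemma~\ref{ratlemma} it may be
assumed that the packing is either $\pack_0$ or $\pack_p'$ with $p$ rational. Let
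$T = \Theta$ in the first case and $T = \Theta_p$ in the second. Then $T$ is a quadratic
series of rank $2(d - 1)$.

Let $z \in K$. Then $\tau_B(z, h) = 0$ for every ball $B$ of the packing that is not the
exterior of a sphere. There is at most one ball of that kind, and if the sphere has
radius $\rho$ then $\tau_B(z, h) \leq h/(2\rho)$ by \eqref{deptheq}. By
Proposition~\ref{posprop} and the M\"obius invariance of $\tau$, there is thus an
$h_0 > 0$ such that
	$$
	\re(\zeta T(z, h)) \geq \frac{1}{100}
	\qquad \text{for all } z \in K \text{ and } 0 < h \leq h_0.
	$$
Consequently $\int T(z, h) \intd{\mu}(z)$ does not tend to $0$ for any
$\mu \in \probs(K)$, and \eqref{limsupeq} follows from Lemma~\ref{testlemma}.

This shows that $\dimf K \leq d - 1$. On the other hand $K$ contains a sphere, and the
Fourier transform of its surface measure is $O(|\xi|^{-(d-1)/2})$.
\end{proof}

\begin{corollary}
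The equality $\dimf K_p = d - 1$ holds for all $p$ in a dense $G_\delta$ subset of\/
$\rea^d$.
\end{corollary}

\begin{proof}
Let $X_n$ be the set of those $p$ for which there is a measure $\mu \in \probs(K_p)$,
supported in $\{|z| \leq n\}$, such that
$|\widehat\mu(\xi)| \leq n|\xi|^{-(d - 1 + 1/n)/2}$ for all $\xi$. The set
$\{ (p, z); \, z \in K_p \}$ is closed, so $X_n$ is closed by weak-$*$ compactness. It
contains no rational point by Theorem~\ref{apollothm}, and is therefore nowhere dense.
If $\dimf K_p > d - 1$ then $p$ lies in some $X_n$, because multiplying a measure by a
smooth non-negative function with compact support does not decrease its Fourier
dimension \cite[Lemma~1]{EPS}. Finally, $\dimf K_p \geq d - 1$ for every $p$ since $K_p$
contains a sphere.
\end{proof}

\section{Continued fraction sets that are not Salem}	\label{seccf}
In this section the role of $\Theta$ is played by the classical functions
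	$$
	\theta(w) = \sum_{n \in \ints} e^{\pi i n^2 w},
	\qquad
	\eta(w) = e\left(\frac{w}{24}\right) \prod_{n = 1}^\infty (1 - e(nw))
	= \sum_{n \in \ints} (-1)^n e^{\pi i (6n + 1)^2 w / 12}
	$$
on the upper half-plane. If $f$ is either of them, then
	\begin{equation}	\label{modeq}
	f(-1/w) = (w/i)^{1/2} f(w), \qquad
	f(-\overline w) = \overline{f(w)}, \qquad
	f(w + a) = \chi(a) f(w).
	\end{equation}
Here $a$ is an even integer and $\chi(a) = 1$ when $f = \theta$, while $a$ is any integer
and $\chi(a) = e(a/24)$ when $f = \eta$. All roots are principal.

For a word $u = (a_1, \ldots, a_n)$ let
	\begin{equation}	\label{gammaeq}
	\gamma_u(x) = [a_1, \ldots, a_{n-1}, a_n + x] = \frac{p + p'x}{q + q'x},
	\qquad I_u = \gamma_u([0, 1]),
	\end{equation}
where $p/q$ and $p'/q'$ are the last two convergents. Then $p'q - pq' = (-1)^n$ and
$q^{-2}/4 \leq |\gamma_u'| \leq q^{-2} \leq 2^{1-n}$ on $[0, 1]$. If $W$ is finite then
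$E(W)$ is the attractor of $\{ \gamma_u; \, u \in W \}$, and by Bowen's formula (see for
instance \cite{MU}),
	\begin{equation}	\label{boweneq}
	\sum_{u \in W} \min_{[0, 1]} |\gamma_u'|^s > 1 \quad \implies \quad \dimh E(W) > s.
	\end{equation}

For $\alpha, \beta \in [0, 1]$ and $t > 0$, let
	$$
	w = w(\alpha, \beta, t) = \frac{\beta + it}{1 - i\alpha t},
	\qquad
	\Psi(\alpha, \beta, t) =
	e^{-\pi i/8} \, \frac{((1 + \alpha\beta)t)^{1/4}}{(1 - i\alpha t)^{1/2}} \, f(w).
	$$
As $t$ increases, $w$ moves along the hyperbolic geodesic from $\beta$ to $-1/\alpha$.
Moreover,
	\begin{equation}	\label{polareq}
	\im w = \frac{(1 + \alpha\beta)t}{1 + \alpha^2t^2},
	\qquad
	\Psi(\alpha, \beta, t) = e^{i\omega} (\im w)^{1/4} f(w)
	\quad \text{with } |\omega| \leq \frac{\pi}{8}.
	\end{equation}
The function $\Psi(0, x, h) = e^{-\pi i/8} h^{1/4} f(x + ih)$ is a quadratic series of
rank $1$.

\begin{lemma}	\label{renormlemma}
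Let $a$ be a positive integer, even if $f = \theta$. Let $\alpha, \beta' \in [0, 1]$ and
$t > 0$, and put
	$$
	\alpha' = \frac{1}{a + \alpha}, \qquad
	\beta = \frac{1}{a + \beta'}, \qquad
	t' = (a + \alpha)(a + \beta')t.
	$$
Then $w' = w(\alpha', \beta', t')$ equals $1/\overline w - a$, and
	$$
	\Psi(\alpha, \beta, t) = \overline{\chi(a) \Psi(\alpha', \beta', t')}.
	$$
\end{lemma}

\begin{proof}
Since $1 - a\beta = \beta\beta'$ and $\alpha't' = t/\beta$,
	$$
	\frac{1}{\overline w} - a = \frac{1 - a\beta + i(a + \alpha)t}{\beta - it}
	= \frac{\beta' + it'}{1 - i\alpha't'} = w'.
	$$
By \eqref{modeq} it follows that
	$$
	\overline{\chi(a) f(w')} = f(-1/w) =
	e^{-\pi i/4} \, \frac{(\beta + it)^{1/2}}{(1 - i\alpha t)^{1/2}} \, f(w).
	$$
The lemma is obtained by inserting this in the definition of
$\Psi(\alpha', \beta', t')$, together with the identities
$1 + i\alpha't' = (\beta + it)/\beta$ and
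$(1 + \alpha'\beta')t'\beta^2 = (1 + \alpha\beta)t$.
\end{proof}

The lemma will be iterated along sequences that satisfy
	\begin{equation}	\label{receq}
	\alpha_n = \frac{1}{a_n + \alpha_{n-1}}, \qquad
	\beta_{n-1} = \frac{1}{a_n + \beta_n},
	\end{equation}
and we then write $\lambda_n = (a_n + \alpha_{n-1})(a_n + \beta_n)$ and
$L_n = \lambda_1 \cdots \lambda_n$. For an irrational number $x = [a_1, a_2, \ldots]$ we
take $\alpha_0 = 0$ and $\beta_n = [a_{n+1}, a_{n+2}, \ldots]$. In this case $L_n$
increases from $L_0 = 1$ to infinity.

\subsection{Even partial quotients}

\begin{theorem}	\label{eventhm}
Let $E = E(\{2, 4, 6, \ldots\})$. Then every $\mu \in \probs(E)$ satisfies
	$$
	\limsup_{|\xi| \to \infty} |\widehat\mu(\xi)| |\xi|^{1/4} > 0,
	$$
and in particular $\dimf E \leq 1/2$.
\end{theorem}

\begin{proof}
Take $f = \theta$. By Lemma~\ref{testlemma} it suffices to show that
$\re\Psi(0, x, h) \geq 0.7$ for all $x \in E$ and $0 < h \leq 1$. Choose $n \geq 1$ such
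that $t = L_nh$ lies in $[1, \lambda_n]$. Then
	$$
	\re\Psi(0, x, h) = \re\Psi(\alpha_n, \beta_n, t)
	$$
by Lemma~\ref{renormlemma}. All $\alpha_j$ and $\beta_j$ lie in $[0, 1/2]$, so
\eqref{polareq} and the relation $w' = 1/\overline w - a$ give
	$$
	\im w(\alpha_n, \beta_n, 1) = \frac{1 + \alpha_n\beta_n}{1 + \alpha_n^2} \geq \frac{4}{5},
	\qquad
	\im w(\alpha_n, \beta_n, \lambda_n) =
	\frac{1 + \alpha_{n-1}\beta_{n-1}}{1 + \beta_{n-1}^2} \geq \frac{4}{5}.
	$$
The imaginary part on a geodesic segment is smallest at an endpoint. Hence
$w = w(\alpha_n, \beta_n, t)$ has $\im w \geq 4/5$, and
	$$
	|\theta(w) - 1| \leq 2\sum_{j = 1}^\infty e^{-4\pi j^2/5} < 0.17.
	$$
By \eqref{polareq},
$\re\Psi(\alpha_n, \beta_n, t) \geq (4/5)^{1/4}(\cos(\pi/8) - 0.17) > 0.7$.
\end{proof}

\begin{example}
Let $E$ be the attractor of the seven maps $x \mapsto 1/(a + x)$, where
$a = 2, 4, \ldots, 14$. Since $1/3 + 1/5 + \ldots + 1/15 > 1$, it follows from
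\eqref{boweneq} that $\dimh E > 1/2$. Together with \cite{QR} and Theorem~\ref{eventhm},
this gives
	$$
	0 < \dimf E \leq \frac{1}{2} < \dimh E.
	$$
\end{example}

\subsection{Sets of large Hausdorff dimension}
From now on $f = \eta$. The function $(\im w)^{1/4}|\eta(w)|$ is invariant under the
modular group and tends to $0$ at the cusp, so $\Psi$ is bounded. This is what makes it
possible to estimate the modified Fourier dimension.

Let $u = (a_1, \ldots, a_n)$ be a word of even length and let $\alpha, \beta \in [0, 1]$.
Solve \eqref{receq} with $\alpha_0 = \alpha$ and $\beta_n = \beta$, and put
	$$
	S(u; \alpha, \beta) = \int_{1/L_n}^1 \Psi(\alpha_0, \beta_0, t) \, \frac{\mathrm{d}t}{t},
	\qquad
	\chi(u) = e\left( \frac{-a_1 + a_2 - \ldots - a_{n-1} + a_n}{24} \right).
	$$
By Lemma~\ref{renormlemma},
$\Psi(\alpha_0, \beta_0, t) = \chi(u)\Psi(\alpha_n, \beta_n, L_nt)$. Thus if $u$ and $v$
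have even length then
	\begin{equation}	\label{cocycleeq}
	S(uv; \alpha, \beta) = S(u; \alpha, \beta_n) + \chi(u) S(v; \alpha_n, \beta),
	\end{equation}
where $n$ is the length of $u$ and the sequences are those of the word $uv$.

\begin{lemma}	\label{sumlemma}
For every $N$ there is a constant $C$ such that the following holds for words of even
length with letters in $\{1, \ldots, N\}$. The oscillation of $S(u; \alpha, \beta)$ over
$(\alpha, \beta) \in [0, 1]^2$ is at most $C$, and $|S(u; \alpha, \beta)| \leq C$ if $u$
has length $2$. Moreover, there is a $\sigma > 0$ such that the word $1^{2l}$, consisting
of $2l$ ones, satisfies
	$$
	\re S(1^{2l}; \alpha, \beta) \geq l\sigma - C
	$$
for all $l$, $\alpha$ and $\beta$.
\end{lemma}

\begin{proof}
For each of the finitely many words of length $2$, the function $S$ is smooth on
$[0, 1]^2$, and hence bounded and Lipschitz. For a word of length $n$, a change of
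$(\alpha, \beta)$ moves $\alpha_j$ by at most $2^{1-j}$ and $\beta_j$ by at most
$2^{1-(n-j)}$. The bound for the oscillation follows by splitting the word into pairs of
letters, using \eqref{cocycleeq}, and summing two geometric series.

Let $\kappa = (\sqrt5 - 1)/2$ and $\lambda = \kappa^{-2}$. For a word of ones with
$\alpha = \beta = \kappa$, all $\alpha_j$ and $\beta_j$ equal $\kappa$ and all
$\lambda_j$ equal $\lambda$. Thus $S(1^{2l}; \kappa, \kappa) = lS(1^2; \kappa, \kappa)$,
and it suffices to show that $\re\Psi(\kappa, \kappa, t) > 0$ for all $t$. For
$t \in [1, \lambda]$, the point $w$ lies on the geodesic segment from $i$ to $-1 + i$,
where $|\re w| \leq 1$ and $\im w \geq 1$. The product formula shows that
$|\arg\eta(w)| \leq \pi/12 + 0.01$ there. Since
$\Psi(\kappa, \kappa, t) = \overline{e(1/24)\Psi(\kappa, \kappa, \lambda t)}$, it follows
from \eqref{polareq} that
	$$
	|\arg\Psi(\kappa, \kappa, t)| \leq
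	\frac{\pi}{8} + \frac{\pi}{12} + \frac{\pi}{12} + 0.01 < \frac{\pi}{2}
	$$
for $t \in [1/\lambda, \lambda]$. The same relation shows that $\Psi(\kappa, \kappa, t)$
is invariant under $t \mapsto \lambda^2t$, so the inequality holds for all $t$.
\end{proof}

\begin{theorem}	\label{largethm}
For every $s < 1$ there is a finite set $W$ of words of the same even length such that
	$$
	\dimh E(W) > s \qquad \text{and} \qquad \dimfm E(W) \leq \frac{1}{2}.
	$$
\end{theorem}

\begin{proof}
It may be assumed that $s > 0$. By a theorem of Jarn\'{\i}k \cite{jarnik} there is an
$N \geq 24$ such that $\dimh E(\{1, \ldots, N\}) > s$. Let $C$ and $\sigma$ be as in
Lemma~\ref{sumlemma}, and fix $l$ such that $l\sigma \geq 4C + 1$. Let $n$ be even, and
extend each $u \in \{1, \ldots, N\}^n$ to a word
	$$
	\tilde u = (1, b) \, u \, (1, b') \, 1^{2l}
	$$
as follows. The words $(1, 1)$ and $(1, 13)$ have $\chi = 1$ and $\chi = -1$
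respectively, so $b \in \{1, 13\}$ can be chosen such that
$\re\big(\chi((1, b)) S(u; 0, 0)\big) \geq 0$. Then choose $b' \in \{1, \ldots, 24\}$ such
that $\chi(\tilde u) = 1$. By \eqref{cocycleeq} and Lemma~\ref{sumlemma},
	\begin{equation}	\label{gaineq}
	\re S(\tilde u; \alpha, \beta) \geq -3C + (l\sigma - C) \geq 1
	\qquad \text{for all } \alpha, \beta \in [0, 1].
	\end{equation}
Let $W$ be the set of all the words $\tilde u$.

These words are distinct, and $\min |\gamma_{\tilde u}'| \gtrsim |I_u|$ with a constant
that does not depend on $n$. The intervals $I_u$ cover $E(\{1, \ldots, N\})$, which has
infinite $s$-dimensional Hausdorff measure, so $\sum_u |I_u|^s \to \infty$ as
$n \to \infty$. By \eqref{boweneq}, $n$ can be fixed so that $\dimh E(W) > s$.

For the other inequality, consider the uniformly bounded functions
	$$
	A_h(x) = \frac{1}{\log(1/h)} \int_h^1 \re\Psi(0, x, t) \, \frac{\mathrm{d}t}{t},
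	\qquad 0 < h < 1.
	$$
Let $x \in E(W)$ and let $n'$ be the length of the words in $W$. By \eqref{cocycleeq} and
\eqref{gaineq}, the integral is at least $j$ when $h = 1/L_{jn'}$. Since $\Psi$ is
bounded and $1 \leq \lambda_i \leq (N + 1)^2$ for all $i$, this gives
	\begin{equation}	\label{liminfeq}
	\liminf_{h \to 0} A_h(x) \geq \frac{1}{2n'\log(N + 1)}
	\qquad \text{for all } x \in E(W).
	\end{equation}

Now let $\mu \in \probs(\rea)$ have $\dimf\mu > 1/2$. If $\psi$ is smooth, non-negative
and compactly supported, then $\dimf(\psi\mu) > 1/2$ by \cite[Lemma~1]{EPS}, and
Lemma~\ref{testlemma} shows that
	$$
	\lim_{h \to 0} \int A_h \psi \intd{\mu} = 0.
	$$
Such functions span a dense subspace of $L^1(\mu)$ and the $A_h$ are uniformly bounded,
so the same is true when $\psi$ is the indicator function of $E(W)$. By \eqref{liminfeq}
and Fatou's lemma, $\mu(E(W)) = 0$.
\end{proof}

\section{M\"obius images}	\label{secmobius}
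Let $\varphi_\alpha(x) = x/(1 + \alpha x)$. The purpose of this section is to show that
the bound in Theorem~\ref{largethm} does not survive a typical change of coordinates of
this form.

\begin{theorem}	\label{mobiusthm}
Let $W$ be a finite set of words of the same length and let $\delta = \dimh E(W)$. Then
	$$
	\dimf \varphi_\alpha(E(W)) \geq \frac{4\delta - 2}{3}
	$$
for Lebesgue almost every $\alpha \in [0, 1]$.
\end{theorem}

The proof uses the decoupling theorem for the parabola \cite[Theorem~1.1]{BDe}, in the
following standard form.

\begin{theorem}[Bourgain and Demeter]	\label{decthm}
Let $0 < r < 1$ and let $\{ J_u \}$ be non-overlapping subintervals of $[0, 2]$ with
lengths in $[r/C, Cr]$. Suppose that $f_u$ is a Schwartz function on $\rea^2$ whose
Fourier transform is supported in the $r^2$-neighbourhood of
$\{ (t, t^2); \, t \in J_u \}$. Then for every $\varepsilon > 0$,
	$$
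	\Big\| \sum_u f_u \Big\|_6 \lesssim
	r^{-\varepsilon} \Big( \sum_u \| f_u \|_6^2 \Big)^{1/2},
	$$
with a constant that depends only on $C$ and $\varepsilon$.
\end{theorem}

It may be assumed that $\delta > 1/2$. After replacing $W$ by the set of concatenations of
two of its words, it may also be assumed that the words have even length. Let $\mu$ be
the conformal measure on $E(W)$ (see \cite{MU}). This is the probability measure such that
$\mu = \sum_{u \in W} \mu_u$, where $\mu_u$ denotes the image of
$|\gamma_u'|^\delta \intd{\mu}$ under $\gamma_u$. Put
	$$
	G(\xi, \alpha) = \int e(\xi\varphi_\alpha(x)) \, \varphi_\alpha'(x)^\delta \intd{\mu}(x),
	\qquad
	M(R) = \int_0^1 \int_R^{2R} |G(\xi, \alpha)|^6 \intd{\xi} \intd{\alpha}.
	$$

\begin{lemma}	\label{momentlemma}
For every $\varepsilon > 0$ one has $M(R) \lesssim R^{2 - 4\delta + 2\varepsilon}$ for
$R \geq 1$.
\end{lemma}

\begin{proof}
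Constants may depend on $W$ and $\varepsilon$. Let $R$ be large and put $r = R^{-1/10}$.
With the notation of \eqref{gammaeq}, let $\words$ be the set of minimal concatenations
$u$ of words from $W$ such that $q^{-2} \leq r$. For $u \in \words$ both $q^{-2}$ and
$|I_u|$ are comparable to $r$, the mass of $\mu_u$ is comparable to $r^\delta$, and
$\mu = \sum_{u \in \words} \mu_u$. In particular $\#\words \lesssim r^{-\delta}$. Let
$G_u$ be defined as $G$ but with $\mu_u$ in place of $\mu$, and let
	$$
	\Omega_1 = \left[\tfrac{3}{4}R, \tfrac{5}{2}R\right] \times \left[-\tfrac14, \tfrac54\right],
	\qquad
	\Omega_2 = \left[\tfrac{1}{2}R, 3R\right] \times \left[-\tfrac12, \tfrac32\right].
	$$

The first step is to show that
	\begin{equation}	\label{decoupledeq}
	M(R) \lesssim r^{-\varepsilon}
	\left( r^{-2\delta} \sum_{u \in \words} \int_{\Omega_2} |G_u|^6 + R^{-2} \right).
	\end{equation}
Fix $(\xi, \alpha) \in \Omega_1$ and let $D$ be the disc in $\rea^2$ with centre $0$ and
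radius $R^{1/4}$. Since $\partial_\alpha\varphi_\alpha = -\varphi_\alpha^2$, Taylor's
formula gives
	$$
	(\xi + s)\varphi_{\alpha - t/\xi} =
	\xi\varphi_\alpha + s\varphi_\alpha + t\varphi_\alpha^2 + O(R^{-1/2}),
	\qquad
	\varphi_{\alpha - t/\xi}' = \varphi_\alpha' + O(R^{-3/4})
	$$
on $[0, 1]$ for $(s, t) \in D$. Thus
	\begin{equation}	\label{lineareq}
	G_u(\xi + s, \, \alpha - t/\xi) = Z_u(s, t) + O(R^{-1/2}r^\delta)
	\qquad \text{for } (s, t) \in D,
	\end{equation}
where
	$$
	Z_u(s, t) = \int e\left( s\varphi_\alpha + t\varphi_\alpha^2 \right)
	e(\xi\varphi_\alpha) \, (\varphi_\alpha')^\delta \intd{\mu_u}.
	$$
The Fourier transform of $Z_u$ is supported on the arc of the parabola over
$\varphi_\alpha(I_u)$. Fix a non-zero Schwartz function $\psi$ whose Fourier transform is
supported in the unit disc, and let $\nu$ be the probability measure with density
proportional to $|\psi(r^2s, r^2t)|^6$. Theorem~\ref{decthm}, applied to the functions
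$Z_u(s, t)\psi(r^2s, r^2t)$ and followed by H\"older's inequality, gives
	$$
	\int \Big| \sum_{u \in \words} Z_u \Big|^6 \intd{\nu} \lesssim
	r^{-\varepsilon - 2\delta} \sum_{u \in \words} \int |Z_u|^6 \intd{\nu}.
	$$
Here $|Z_u| \lesssim r^\delta$, and $\nu(\rea^2 \setminus D) \lesssim R^{-3}$ because
$r^{-2} = R^{1/5}$. It therefore follows from \eqref{lineareq} that
	\begin{multline*}
	\int_D |G(\xi + s, \, \alpha - t/\xi)|^6 \intd{\nu}(s, t) \\
	\lesssim
	r^{-\varepsilon} \left( r^{-2\delta} \sum_{u \in \words}
	\int_D |G_u(\xi + s, \, \alpha - t/\xi)|^6 \intd{\nu}(s, t) + R^{-3} \right).
	\end{multline*}
For fixed $(s, t) \in D$, the map $(\xi, \alpha) \mapsto (\xi + s, \, \alpha - t/\xi)$
preserves area, and the image of $\Omega_1$ contains $[R, 2R] \times [0, 1]$ and is
contained in $\Omega_2$. Integration over $\Omega_1$ now gives \eqref{decoupledeq}.

The second step is to rescale the pieces. Since $p'q - pq' = 1$,
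	$$
	\varphi_\alpha \circ \gamma_u = \varphi_\alpha(p/q) + \rho\,\varphi_{\alpha'},
	\qquad \text{where} \quad
	\rho = \frac{1}{(q + \alpha p)^2}, \quad
	\alpha' = \frac{q' + \alpha p'}{q + \alpha p},
	$$
and hence $|G_u(\xi, \alpha)| = \rho^\delta |G(\rho\xi, \alpha')|$. On $\Omega_2$ the
number $\rho$ is comparable to $r$ and $\mathrm{d}\alpha'/\mathrm{d}\alpha = \rho$, so
$(\xi, \alpha) \mapsto (\rho\xi, \alpha')$ is injective with Jacobian $\rho^2$. The number
$\alpha' = [a_n, \ldots, a_2, a_1 + \alpha]$ lies in $[0, 1]$, at distance $O(r)$ from
$q'/q = [a_n, \ldots, a_1]$. A rational number has only one expansion of even length, so
the fractions $q'/q$ for $u \in \words$ are distinct, and their mutual distances are
$\gtrsim r$. The images of $\Omega_2$ thus have bounded overlap, and there is a constant
$C_0$ such that
	$$
	\sum_{u \in \words} \int_{\Omega_2} |G_u|^6 \lesssim
	r^{6\delta - 2} \max_{rR/C_0 \leq R' \leq C_0rR} M(R').
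	$$

Suppose that $M(R') \leq C (R')^{2 - 4\delta + 2\varepsilon}$ for $1 \leq R' \leq R/2$.
Since $\delta \leq 1$, the last inequality and \eqref{decoupledeq} give
	$$
	M(R) \leq C_1 \left( C r^\varepsilon + 1 \right) R^{2 - 4\delta + 2\varepsilon},
	$$
where $C_1$ does not depend on $C$. There is an $R_0$ such that the argument applies and
$C_1r^\varepsilon \leq 1/2$ for all $R \geq R_0$. If $C \geq 2C_1$ is chosen so large that
the desired bound holds for $R \leq R_0$, then it follows for all $R$ by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mobiusthm}]
Let $0 < s < 4\delta - 2$. Since $|G|$ is bounded and even in $\xi$,
Lemma~\ref{momentlemma} and Fubini's theorem show that
	$$
	\int_\rea |G(\xi, \alpha)|^6 (1 + |\xi|)^s \intd{\xi} < \infty
	$$
for almost every $\alpha \in [0, 1]$. Fix such an $\alpha$. Then
$G(-\xi, \alpha) = \widehat\nu(\xi)$ for a non-zero finite positive measure $\nu$ on
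$\varphi_\alpha(E(W)) \subset [0, 1]$. If $\psi$ is smooth, compactly supported and equal
to $1$ on $[0, 1]$, then $\widehat\nu = \widehat\nu * \widehat\psi$, and H\"older's
inequality gives
	$$
	|\widehat\nu(\xi)|^6 (1 + |\xi|)^s \lesssim
	\int |\widehat\nu(t)|^6 (1 + |t|)^s \, |\widehat\psi(\xi - t)| (1 + |\xi - t|)^s \intd{t}
	\lesssim 1.
	$$
Thus $\dimf\nu \geq s/3$. Letting $s$ increase to $4\delta - 2$ along a sequence completes
the proof.
\end{proof}

\begin{corollary}
For every $s < 2/3$ there is a finite set $W$ such that
	$$
	\dimfm E(W) \leq \frac{1}{2}
	\qquad \text{and} \qquad
	\dimf \varphi_\alpha(E(W)) > s \quad \text{for almost every } \alpha \in [0, 1].
	$$
\end{corollary}

\begin{proof}
Apply Theorem~\ref{mobiusthm} to a set from Theorem~\ref{largethm} whose Hausdorff
dimension is greater than $(3s + 2)/4$.
\end{proof}

\end{document}
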